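\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Fatou--Bieberbach Domains in the Complement
\medskip\\ of the Coordinate Hyperplanes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}\small\sl
For every $n\ge 3$ we construct an injective holomorphic map from $\CC^n$ into $(\CC^*)^n$. As a consequence we determine, in these dimensions, which finite unions of hyperplanes a Fatou--Bieberbach domain can omit. For $n=2$ we obtain a locally biholomorphic map that is at most two-to-one.
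\end{quotation}

\setcounter{section}{-1}
\section{Introduction}

Our subject is the existence of injective holomorphic maps from $\CC^n$ into $(\CC^*)^n$, where $\CC^*:=\CC\setminus\{0\}$. The image of such a map is a Fatou--Bieberbach domain, i.e., a proper subdomain of $\CC^n$ biholomorphic to $\CC^n$, that misses all $n$ coordinate hyperplanes.

The question whether such domains exist goes back to Rosay and Rudin \cite{RR} and is best known for $n=2$. To our knowledge it has not been answered in any dimension $n\ge2$. By a theorem of Borel, $n+1$ affine hyperplanes cannot be omitted (see \cite{B}, \cite{G}). One line in $\CC^2$ can be omitted (\cite{N}, \cite{RR}), and so can $n-1$ coordinate hyperplanes in $\CC^n$. Indeed, by Varolin's results \cite{V1}, \cite{V2}, the manifold $\CC\times(\CC^*)^{n-1}$ has the density property, and every $n$-dimensional Stein manifold with this property contains a copy of $\CC^n$ (see \cite{FK} for a survey and \cite{HKR} for recent work). That argument needs an automorphism of the target with an attracting fixed point, and no such automorphism of $(\CC^*)^n$ is known.

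We work on the universal cover instead. There the task is to place a Fatou--Bieberbach domain so that it is disjoint from its translates by the nonzero vectors of $2\pi i\ZZ^n$, and all of $\hbox{Aut}(\CC^n)$ is available for moving it. We replace this huge group by its compact subgroup $U_n$, whose orbits are real hypersurfaces filling spherical layers, and argue on the orbits. Isaev and Kruzhilin \cite{IK} also pass to $U_n$ in their characterization of $\CC^n$. Here this step reduces the problem to a single estimate, for the part of a spherical layer occupied by differences of points of the domain. Averaging over $U_n$ was used earlier by Winkelmann \cite{W} to show that sparse discrete sets are tame, and Buzzard and Lu \cite{BL} found Fatou--Bieberbach domains that avoid a neighborhood of a lattice. In those works the set to be moved or avoided is given in advance, whereas our domain has to avoid copies of itself.

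In Section 1 we describe the domain $\Omega$ that will be moved. It is a basin of a polynomial automorphism and stays close to an algebraic curve.

Section 2 contains the main estimate. For $n\ge3$ and any $\varepsilon>0$ one can choose $\Omega$ so that the set $\Omega-\Omega$ has volume $O(r^{2+\varepsilon})$ in the ball of radius $r$ (Proposition \ref{volume}).

In Section 3 we average over $U_n$. We find that, for $n\ge3$, the quotient $\CC^n/\Lambda$ contains a copy of $\CC^n$ for every discrete subgroup $\Lambda\subset\CC^n$ of rank at most $2n-3$ (Theorem \ref{quotient}). This covers $(\CC^*)^n$.

For $n=2$ we do not obtain an injective map, and that case of the question is left open. In Section 4 we show that there is a locally biholomorphic map $\CC^2\to(\CC^*)^2$ with at most two points in each fiber (Theorem \ref{two}).

In Section 5 we combine these results with the classification in \cite{IK} and decide which manifolds of dimension $n\ge3$ with an effective action of $U_n$ contain a copy of $\CC^n$ (Theorem \ref{unitary}). The classification itself is used only there. Finally, in Section 6 we prove the following characterization.
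\medskip

\noindent{\bf THEOREM \ref{char}} {\sl Let $n\ge3$, and let $H_1,\dots,H_k$, $k\ge1$, be distinct affine complex hyperplanes in $\CC^n$. A Fatou--Bieberbach domain disjoint from $H_1\cup\dots\cup H_k$ exists if and only if the normal vectors of these hyperplanes are linearly independent.}

\section{A Basin Close to a Curve}

Fix integers $n\ge2$ and $d\ge2$, and consider the polynomial automorphism
$$
h(x_1,\dots,x_n):=(x_2,\dots,x_n,\;x_n^d+2x_1)
$$
of $\CC^n$. It is a H\'enon map for $n=2$ and a shift-like map in the sense of \cite{BP} in general. Put
$$
\Omega=\Omega_{n,d}:=\{x\in\CC^n: h^{-k}(x)\to0\ \hbox{as}\ k\to+\infty\}.
$$

We use Theorem 9.1 of \cite{RR}, which says the following. Let $f$ be an automorphism of $\CC^n$ fixing $0$, and suppose that the eigenvalues of $A:=f'(0)$, ordered by decreasing modulus, satisfy $|\lambda_1|^2<|\lambda_n|$. Then the basin of attraction of $0$ is a domain, and on it $A^{-k}f^k$ converges locally uniformly to a biholomorphic map onto $\CC^n$.

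Since $h'(0)^n=2\cdot\hbox{id}$, all eigenvalues of $(h^{-1})'(0)$ have modulus $2^{-1/n}$, so the theorem applies to $f=h^{-1}$. The Jacobian of $h$ is constant, so each map $A^{-k}f^k$ has Jacobian $1$. Inverting the limit, we obtain a biholomorphic map
\begin{equation}
\Phi:\CC^n\to\Omega,\qquad \det\Phi'\equiv1.\label{Phi}
\end{equation}

All that we need to know about the shape of $\Omega$ is contained in the next lemma. Its proof is the usual filtration argument for H\'enon maps.

\begin{lemma}\label{shape}\sl Let $x\in\Omega$ and $X\ge\max(1,|x_{n-1}|)$. Then
\begin{equation}
|x_n-x_{n-1}^d|\le6X^{1/d}.\label{top}
\end{equation}
If $n\ge3$, then also
\begin{equation}
|x_{n-1}-x_{n-2}^d|\le6X^{1/d},\qquad |x_j|\le3X^{1/d}\quad(1\le j\le n-2).\label{lower}
\end{equation}
\end{lemma}

\pf Extend the coordinates of $x$ to a sequence $(x_k)_{k\in\ZZ}$ by the rule $h^k(x)=(x_{k+1},\dots,x_{k+n})$. Then
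$$
x_{k+1}=x_k^d+2x_{k-n+1},
$$
and $x_k\to0$ as $k\to-\infty$. In particular, $x_n-x_{n-1}^d=2x_0$ and $x_{n-1}-x_{n-2}^d=2x_{-1}$. It is therefore enough to show that $|x_j|\le3X^{1/d}$ for all integers $j\le n-2$.

This is clear if $|x_j|\le3$ for all such $j$. Otherwise there is a least index $k_0\le n-2$ with $|x_{k_0}|>3$. Call an index $k$ dominant if $|x_k|>3$ and $|x_k|\ge|x_j|$ for all $j\le k$. The index $k_0$ is dominant. If $k$ is dominant, then
$$
|x_{k+1}|\ge|x_k|^d-2|x_k|\ge\tfrac13|x_k|^d\ge|x_k|,
$$
so $k+1$ is dominant as well. Hence $n-2$ is dominant, and for $j\le n-2$ we get $|x_j|\le|x_{n-2}|\le(3|x_{n-1}|)^{1/d}\le3X^{1/d}$.\eop

To extract roots in (\ref{top}) and (\ref{lower}) we use an elementary inequality.

\begin{lemma}\label{root}\sl Let $p,q\in\CC$ and $X:=\max(|p|,|q|)>0$. Then there is a $d$th root of unity $\omega$ such that
$$
|p-\omega q|\le\frac{|p^d-q^d|}{\bigl(X\sin(\pi/d)\bigr)^{d-1}}.
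$$
\end{lemma}

\pf Choose $\omega$ for which $|p-\omega q|$ is smallest. For any other $d$th root of unity $\omega'$ we have
$$
2|p-\omega'q|\ge|p-\omega'q|+|p-\omega q|=|p/\omega'-q|+|p/\omega-q|.
$$
The middle expression is at least $2|q|\sin(\pi/d)$, and the last one is at least $2|p|\sin(\pi/d)$. Thus $|p-\omega'q|\ge X\sin(\pi/d)$. The lemma now follows from the factorization $p^d-q^d=(p-\omega q)\prod_{\omega'\ne\omega}(p-\omega'q)$.\eop

\section{The Set of Differences}

A translate $\Omega+v$ meets $\Omega$ exactly when $v$ belongs to the open set
$$
D=D_{n,d}:=\{x-y:\ x,y\in\Omega_{n,d}\}.
$$
In this section we show that $D$ is small if $n\ge3$ and $d$ is large. We write $\vol$ for Lebesgue measure and $B_r^n$ for the ball of radius $r$ about the origin.

\begin{proposition}\label{volume}\sl Let $n\ge3$ and $d\ge2n$. Then there is a constant $C$ such that
$$
\vol(D\cap B_r^n)\le C\,r^{2+4n/d}\qquad\hbox{for all } r\ge1.
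$$
\end{proposition}

\pf All constants below depend only on $n$ and $d$, and $C$ may change from line to line. For $v\in\CC^n$ write $v':=(v_1,\dots,v_{n-1})$. The last coordinate of a point of $B_r^n$ lies in a disc of area $\pi r^2$. It therefore suffices to cover $\{v':v\in D\cap B_r^n\}$ by countably many compact subsets of $\CC^{n-1}$ of total volume at most $Cr^{4n/d}$.

Put $N_0:=Kr^{2/d}$, where the constant $K\ge1$ will be fixed in Case 3. Let $v=x-y$ with $x,y\in\Omega$ and $|v|<r$, and put
$$
X:=\max(|x_{n-1}|,|y_{n-1}|).
$$

{\bf Case 1.} $X\le N_0$.
\smallskip

Lemma \ref{shape}, applied with $N_0$ in place of $X$, gives $|v_j|\le6N_0$ for $j\le n-2$. We also have $|v_{n-1}|\le2N_0$. So $v'$ lies in a fixed polydisc of volume at most $CK^{2n}r^{4n/d}$.
\medskip

In the remaining cases $X>N_0$. Let $N$ be the number of the form $2^kN_0$, $k\ge0$, for which $N<X\le2N$. By (\ref{lower}),
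\begin{equation}
|v_j|\le CN^{1/d}\qquad(1\le j\le n-2).\label{small}
\end{equation}
Since $r\le N^{d/2}$, inequality (\ref{top}) gives
$$
|x_{n-1}^d-y_{n-1}^d|\le|v_n|+12(2N)^{1/d}\le CN^{d/2}.
$$
By Lemma \ref{root} there is a $d$th root of unity $\omega$ with $|y_{n-1}-\omega x_{n-1}|\le CN^{1-d/2}$. As $d\ge4$, this yields
\begin{equation}
|y_{n-1}-\omega x_{n-1}|\le C_1/N,\label{sheets}
\end{equation}
where $C_1$ does not depend on $K$.
\medskip

{\bf Case 2.} $X>N_0$ and $\omega=1$.
\smallskip

Here $|v_{n-1}|\le C_1/N$. Together with (\ref{small}), this puts $v'$ in a polydisc that depends only on $N$ and has volume at most
$$
CN^{-2+2(n-2)/d}\le C/N.
$$
The sum of these volumes over all $N=2^kN_0$ is at most $C$.
\medskip

{\bf Case 3.} $X>N_0$ and $\omega\ne1$.
\smallskip

Put $u:=v_{n-1}/(1-\omega)$. By (\ref{sheets}),
\begin{equation}
|x_{n-1}-u|\le C_2/N,\qquad|y_{n-1}-\omega u|\le C_2/N,\label{u}
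\end{equation}
where $C_2$ does not depend on $K$. Fix $K$ so that $K^2\ge2C_2$. Then $|u|\ge X-C_2/N\ge N/2$. On the other hand $|u|\le r/|1-\omega|$, so this case occurs only for $N\le Cr$.

We now show that $v_{n-1}$ nearly determines $v_{n-2}$; this is where the condition $n\ge3$ is needed. From (\ref{lower}) and (\ref{u}) we obtain
$$
|x_{n-2}^d-u|\le CN^{1/d},\qquad|y_{n-2}^d-\omega u|\le CN^{1/d}.
$$
The $d$th roots of $u$ and of $\omega u$ have modulus at least $(N/2)^{1/d}$. By Lemma \ref{root}, there are $p,q\in\CC$ with $p^d=u$ and $q^d=\omega u$ such that $|x_{n-2}-p|$ and $|y_{n-2}-q|$ are at most $CN^{-1+2/d}$. Consequently, $v'$ lies in the compact set $Q_{N,\omega}\subset\CC^{n-1}$ defined by the following conditions:
\smallskip

\noindent(i) $|v_{n-1}|\le4N$;

\noindent(ii) $|v_{n-2}-(p-q)|\le CN^{-1+2/d}$ for some $p,q$ with $p^d=v_{n-1}/(1-\omega)$ and $q^d=\omega v_{n-1}/(1-\omega)$;

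\noindent(iii) $|v_j|\le CN^{1/d}$ for $1\le j\le n-3$.
\smallskip

\noindent For fixed $v_{n-1}$, condition (ii) confines $v_{n-2}$ to at most $d^2$ discs. Fubini's theorem therefore gives
$$
\vol Q_{N,\omega}\le C\,N^2\cdot N^{-2+4/d}\cdot N^{2(n-3)/d}=CN^{2(n-1)/d}.
$$
Summing over the $d-1$ values of $\omega$ and over all $N=2^kN_0\le Cr$, we get at most $Cr^{2(n-1)/d}$.
\medskip

The three cases together give a covering of total volume at most $Cr^{4n/d}$, as required.\eop

\section{The Case of Dimension at Least Three}

We now bring in the unitary group. For $0\le r<R\le\infty$ let $S^n_{r,R}:=\{z\in\CC^n:r<|z|<R\}$ be the corresponding spherical layer.

\begin{lemma}\label{average}\sl Let $\alpha>0$. Let $W\subset\CC^n$ be an open set with $\vol(W\cap B_r^n)\le Cr^{2n-\alpha}$ for all $r\ge1$, and let $E\subset\CC^n\setminus\{0\}$ be a set with $\sum_{v\in E}|v|^{-\alpha}<\infty$. Then there exist $t>0$ and $g\in U_n$ such that $tgv\notin W$ for all $v\in E$.
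\end{lemma}

\pf The set $E$ is at most countable and is bounded away from the origin. Take $R$ so large that $R|v|\ge1$ for all $v\in E$. Equip $(R,2R)\times U_n$ with the probability measure $\nu$ proportional to the product of $t^{2n-1}dt$ and Haar measure.

The $U_n$-orbit of a vector $v\ne0$ is a sphere, and Haar measure induces on it the invariant probability measure. Hence the map $(t,g)\mapsto tgv$ takes $\nu$ to normalized Lebesgue measure on $S^n_{R|v|,2R|v|}$. For $v\in E$ it follows that
$$
\nu\{(t,g):tgv\in W\}\le\frac{\vol\bigl(W\cap B^n_{2R|v|}\bigr)}{\vol S^n_{R|v|,2R|v|}}\le C'R^{-\alpha}|v|^{-\alpha},
$$
where $C'$ depends neither on $R$ nor on $v$. For large $R$ the sum of the right-hand sides over $v\in E$ is less than $1$. Some pair $(t,g)$ then lies in none of these sets.\eop

Combining the lemma with the estimate of Section 2, we arrive at the following statement.

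\begin{proposition}\label{sparse}\sl Let $n\ge3$, and let $E\subset\CC^n\setminus\{0\}$ satisfy $\sum_{v\in E}|v|^{-\alpha}<\infty$ for some $0<\alpha<2n-2$. Then there is an injective holomorphic map $F:\CC^n\to\CC^n$ with $\det F'\equiv1$ such that
$$
F(z)-F(w)\notin E\qquad\hbox{for all } z,w\in\CC^n.
$$
\end{proposition}

\pf Choose $d\ge2n$ with $2+4n/d\le2n-\alpha$. By Proposition \ref{volume}, Lemma \ref{average} applies to $W=D_{n,d}$. It provides a linear map $A=tg$ with $A(E)\cap D=\emptyset$. Put $F:=A^{-1}\circ\Phi\circ A$, where $\Phi$ is the map (\ref{Phi}). Then $F$ is injective and has Jacobian $1$. For all $z,w$ the vector $A(F(z)-F(w))$ lies in $D$, so $F(z)-F(w)\notin E$.\eop

We are now in a position to prove the main result.

\begin{theorem}\label{quotient}\sl Let $n\ge3$, and let $\Lambda\subset\CC^n$ be a discrete subgroup of rank at most $2n-3$. Then there is a volume-preserving injective holomorphic map $\CC^n\to\CC^n/\Lambda$. In particular, there is an injective holomorphic map $f:\CC^n\to(\CC^*)^n$ such that
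$$
\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n}=dz_1\wedge\dots\wedge dz_n.
$$
\end{theorem}

\pf The series $\sum_{v\in\Lambda\setminus\{0\}}|v|^{-\alpha}$ converges whenever $\alpha$ exceeds the rank of $\Lambda$. We may thus apply Proposition \ref{sparse} with $E=\Lambda\setminus\{0\}$ and $\alpha=2n-5/2$. If $F$ is the resulting map and $F(z)-F(w)\in\Lambda$, then $F(z)=F(w)$, and so $z=w$. Hence the composition of $F$ with the projection to $\CC^n/\Lambda$ is injective.

For the last assertion take $\Lambda=2\pi i\ZZ^n$. Its rank is $n$, and $n\le2n-3$ because $n\ge3$. The map $f:=(e^{F_1},\dots,e^{F_n})$ has the required properties.\eop

\begin{remark}\label{ranks}\rm Some restriction on the rank is necessary. If $\Lambda$ has rank $2n$, then $\CC^n/\Lambda$ has finite volume. The Jacobian of an injective holomorphic map $\CC^n\to\CC^n/\Lambda$ would then be a square-integrable entire function, hence identically zero, which is impossible. We do not know what happens for the ranks $2n-2$ and $2n-1$. The first of these includes the case of $(\CC^*)^2$.
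\end{remark}

\section{The Two-Dimensional Case}

In $\CC^2$ two curves in general position intersect, and the argument of Section 2 has no counterpart. What we can still do is exclude triple points. We take $d=4$ and choose the lattice explicitly. Let
$$
\tau:=e^{\pi i/4},\qquad\Gamma:=\ZZ+\tau\ZZ\subset\CC,\qquad\delta:=\min\{|\lambda|:\lambda\in\Gamma\setminus\{0\}\}.
$$
We need an inequality of Liouville type.

\begin{lemma}\label{liouville}\sl There is $c>0$ with the following property. If $\omega,\omega'\in\{i,-1,-i\}$ are distinct and $\lambda,\mu\in\Gamma$ are not both zero, then
$$
|(1-\omega')\lambda-(1-\omega)\mu|\ge\frac{c}{|\lambda|+|\mu|}.
$$
\end{lemma}

\pf Write $\lambda=k+l\tau$ and $\mu=k'+l'\tau$ with $k,l,k',l'\in\ZZ$. The number to be estimated is $a+b\tau$, where
$$
a:=(1-\omega')k-(1-\omega)k',\qquad b:=(1-\omega')l-(1-\omega)l'
$$
are Gaussian integers. The points $1,\omega,\omega'$ are not collinear, so $1-\omega$ and $1-\omega'$ are linearly independent over $\RR$. Hence $(a,b)\ne(0,0)$. Since $\tau\notin\QQ(i)$, the product $(a+b\tau)(a-b\tau)=a^2-ib^2$ is a nonzero Gaussian integer, and its modulus is at least $1$. Finally, $|a-b\tau|$ is bounded by a constant multiple of $|\lambda|+|\mu|$.\eop

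\begin{theorem}\label{two}\sl There is a locally biholomorphic map $\CC^2\to(\CC^*)^2$ each fiber of which has at most two points.
\end{theorem}

\pf Let $\Omega=\Omega_{2,4}$, and for $R\ge2/\delta$ put
$$
\Lambda_R:=\{R(\lambda,\overline\lambda):\lambda\in\Gamma\}\subset\CC^2.
$$
This group is generated by $R(1,1)$ and $R(\tau,\overline\tau)$, which form a basis of $\CC^2$. Hence $\CC^2/\Lambda_R$ is biholomorphic to $(\CC^*)^2$. In view of (\ref{Phi}), it suffices to show that for large $R$ no coset of $\Lambda_R$ contains three points of $\Omega$. Below, $C$ denotes absolute constants.

Suppose that $x,y,z\in\Omega$ are distinct and
$$
x-y=R(\lambda,\overline\lambda),\qquad x-z=R(\mu,\overline\mu),\qquad\lambda,\mu\in\Gamma.
$$
Then $\lambda$, $\mu$ and $\lambda-\mu$ have modulus at least $\delta$. For $X:=\max(|x_1|,|y_1|)$ we have $X\ge R|\lambda|/2\ge1$, and (\ref{top}) gives
$$
|x_1^4-y_1^4|\le R|\lambda|+12X^{1/4}\le14X.
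$$
By Lemma \ref{root}, $|y_1-\omega x_1|\le CX^{-2}$ for some fourth root of unity $\omega$. The same argument applies to the pair $x,z$ and produces a fourth root of unity $\omega'$. Thus
\begin{equation}
|R\lambda-(1-\omega)x_1|\le\frac{C}{(R|\lambda|)^2},\qquad|R\mu-(1-\omega')x_1|\le\frac{C}{(R|\mu|)^2}.\label{pair}
\end{equation}

Take $R$ so large that $C/(R\delta)^2\le R\delta/3$. Then (\ref{pair}) forces $\omega\ne1$, $\omega'\ne1$ and $\omega\ne\omega'$. Since $|1-\omega|$ and $|1-\omega'|$ lie between $\sqrt2$ and $2$, it also shows that $|\lambda|/3\le|\mu|\le3|\lambda|$. Eliminating $x_1$ from (\ref{pair}) and using Lemma \ref{liouville}, we obtain
$$
\frac{cR}{4|\lambda|}\le R\,|(1-\omega')\lambda-(1-\omega)\mu|\le\frac{C}{(R|\lambda|)^2}.
$$
Hence $R^3\delta\le R^3|\lambda|\le4C/c$, which is false for large $R$.\eop

\section{Manifolds with an Action of $U_n$}

Let $\ZZ_m\subset U_n$ be the group of scalar matrices whose entries are $m$th roots of unity. For $\kappa\in\CC^*$ with $|\kappa|\ne1$, let $M_\kappa^n$ be the Hopf manifold $(\CC^n\setminus\{0\})/\{\kappa^j:j\in\ZZ\}$.

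Suppose that $U_n$ acts effectively by biholomorphic transformations on a connected complex manifold $M$ of dimension $n\ge2$. The classification in \cite{IK}, which in the presence of a fixed point is due to Kaup, shows that one of the following holds for some $m\ge1$:
\smallskip

\noindent(a) $M$ is biholomorphic to a ball, to $S^n_{r,R}/\ZZ_m$ with $R<\infty$, or to the quotient by $\ZZ_m$ of a ball blown up at its center;

\noindent(b) $M$ contains a domain biholomorphic to $S^n_{r,\infty}/\ZZ_m$ for some $r\ge0$;

\noindent(c) $M$ is biholomorphic to some $M_\kappa^n/\ZZ_m$.

\begin{theorem}\label{unitary}\sl Let $M$ be as above, with $n\ge3$. Then $M$ contains a domain biholomorphic to $\CC^n$ if and only if every bounded holomorphic function on $M$ is constant.
\end{theorem}

\pf Necessity follows from Liouville's theorem and the identity principle. Assume that every bounded holomorphic function on $M$ is constant. This rules out (a), where $z_1^m$ defines a nonconstant bounded function.

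In case (b) choose $d\ge2n$ with $d\equiv1\pmod m$ and $4n/d\le1$. Then $h$ commutes with $\ZZ_m$, so $\Omega=\Omega_{n,d}$ is $\ZZ_m$-invariant. Let $e:=(1,0,\dots,0)$, and let $E$ consist of $-e$ and the vectors $(\zeta-1)e$ with $\zeta^m=1$, $\zeta\ne1$. Proposition \ref{volume} and Lemma \ref{average}, with $\alpha=1$, give a vector $p=tge$ such that neither $-p$ nor any of the vectors $(\zeta-1)p$ lies in $D$.

The latter condition says that $\Omega+p$ is disjoint from $\zeta(\Omega+p)=\Omega+\zeta p$ for all $\zeta\ne1$. Next, $\Omega$ is a neighborhood of $0$, so $\overline\Omega\subset D$. Hence $-p\notin\overline\Omega$, and $\Omega+p$ misses a ball about the origin. A suitable dilate of $\Omega+p$ therefore lies in $S^n_{r,\infty}$ and projects injectively to $S^n_{r,\infty}/\ZZ_m$.

In case (c) use the coordinates $z_1,z_2/z_1,\dots,z_n/z_1$ on $\{z_1\ne0\}$. Scalars act only on the first of them. So the image of this set in $M_\kappa^n/\ZZ_m$ is the product of an elliptic curve and $\CC^{n-1}$. This product has the form $\CC^n/\Lambda$ with $\Lambda$ of rank $2\le2n-3$, and Theorem \ref{quotient} applies.\eop

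\section{A Characterization of Omitted Hyperplanes}

We end with the theorem announced in the introduction. Its necessity part is classical (cf.\ \cite{G}), and we include the short argument.

\begin{theorem}\label{char}\sl Let $n\ge3$, and let $H_1,\dots,H_k$, $k\ge1$, be distinct affine complex hyperplanes in $\CC^n$. A Fatou--Bieberbach domain disjoint from $H_1\cup\dots\cup H_k$ exists if and only if the normal vectors of these hyperplanes are linearly independent.
\end{theorem}

\pf If the normal vectors are linearly independent, an affine change of coordinates turns $H_j$ into $\{z_j=0\}$ for $j=1,\dots,k$. The image of the map $f$ from Theorem \ref{quotient} misses all these hyperplanes.

Conversely, let $H_j=\{\ell_j=0\}$, where $\ell_j$ is an affine function. Let $f:\CC^n\to\CC^n$ be an injective holomorphic map whose image misses every $H_j$. The entire functions $1,\ell_1\circ f,\dots,\ell_k\circ f$ have no zeros. No ratio of two of them is constant, because $f$ is open and the hyperplanes are distinct. The same is true of their restrictions to a generic complex line.

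Borel's theorem \cite{B} states that zero-free entire functions of one variable, no two of which are proportional, are linearly independent. Hence $1,\ell_1,\dots,\ell_k$ are linearly independent. This means that the linear parts of $\ell_1,\dots,\ell_k$ are linearly independent, and so are the normal vectors.\eop

\end{document}
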